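\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathsf P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[A rigid ball in a fluctuating fluid]{A rigid ball in a fluctuating Stokes fluid:\\ the Stokes--Einstein and Alder--Wainwright laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

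\begin{document}

\begin{abstract}
The hydrodynamic theory of Brownian motion couples a rigid ball to an unsteady Stokes fluid with thermal noise. It is usually linearised by holding the surface of the ball fixed. We keep the no-slip condition on the moving surface of a translating ball. Centring the equations at the ball gives a stochastic evolution equation on a fixed domain, whose equilibrium dynamics we show to exist and to be unique in law. In three dimensions the ball satisfies an invariance principle. Its diffusion coefficient lies strictly below the Stokes--Einstein value, and for large Schmidt number the relative deficit is of the exact order of the inverse Schmidt number. In two dimensions the mean square displacement is of exact order $t\sqrt{\log t}$, as predicted by Wainwright, Alder and Gass. We also identify the prefactor, up to a relative error that vanishes for large Schmidt number.
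\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A suspended particle is driven by the thermal fluctuations of the surrounding fluid, and it is at the same time a moving boundary for that fluid. The classical continuum description, due to Landau and Lifshitz \cite{LL}, adds a white noise to the viscous stress. Consider a ball of radius $r_0$ in a fluid of density $\varrho$, kinematic viscosity $\nu$ and temperature $T$. Measure lengths in units of $r_0$, times in units of $r_0^2/\nu$ and fluid velocities in units of $(k_BT/\varrho r_0^d)^{1/2}$. In the Stokes approximation, the velocity $v$ of the fluid around a ball with centre $q(t)$ obeys
\begin{equation}\label{eq:fluid}
\begin{aligned}
\partial_t v&=\dv\Sigma,\qquad \dv v=0, && |x-q(t)|>1,\\
\Sigma&=-pI+\nabla v+\nabla v^\top+\xi+\xi^\top,\\
v&=\ell(t), && |x-q(t)|=1,
\end{aligned}
\end{equation}
where $\xi$ is a matrix of independent space-time white noises. The ball has mass $m>0$ and translates according to Newton's law,
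\begin{equation}\label{eq:newton}
m\dot\ell=\int_{|x-q(t)|=1}\Sigma n,\qquad \dot q=\eps\ell,\qquad \eps^2=\frac{k_BT}{\varrho\nu^2r_0^{d-2}},
\end{equation}
with $n$ the outer normal of the ball.

The classical treatments \cite{FU,HML} replace $q(t)$ by $0$ in \eqref{eq:fluid}, which makes the system linear and Gaussian. For $d=3$ one then finds the Stokes--Einstein diffusion coefficient, which in our units is $D_0=\eps^2/6\pi$. Its inverse $\Sc=1/D_0$ is the Schmidt number. For $d=2$ one finds a mean square displacement of order $t\log t$.

Both answers are expected to change once the boundary moves. Following the discovery of long-time tails \cite{AW}, Wainwright, Alder and Gass \cite{WAG} argued that in two dimensions the growth of the diffusivity feeds back on the tail and turns $\log t$ into $\sqrt{\log t}$. For a Stokes fluid this argument gives
\begin{equation}\label{eq:heuristic}
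\dot D(t)\approx\frac{\eps^2}{8\pi(1+D(t))\,t},\qquad\text{that is,}\qquad 1+D(t)\approx\Big(1+\frac{\eps^2}{4\pi}\log t\Big)^{1/2}.
\end{equation}
Balboa Usabiaga, Xie, Delgado-Buscalioni and Donev \cite{BXDD} simulated a regularised point particle in a fluctuating fluid. They observed a diffusion coefficient below the Stokes--Einstein value, with a deficit proportional to $1/\Sc$, and explained it by an approximate self-consistent theory. They also point out that most models avoid the no-slip condition on a moving surface because of its difficulty. To our knowledge, neither prediction has been proved for a body with a no-slip surface, and the dynamics \eqref{eq:fluid}--\eqref{eq:newton} have not been constructed.

The closest rigorous results concern a passive Brownian point particle in a prescribed planar velocity field. T\'oth and Valk\'o \cite{TV} proved superdiffusivity in the curl of the Gaussian free field. Cannizzaro, Haunschmid-Sibitz and Toninelli \cite{CHT} obtained the order $\sqrt{\log t}$ up to powers of $\log\log t$, in the sense of Laplace transforms. De Lima Feltes and Weber \cite{dLFW} did the same for a field that evolves by a stochastic heat equation. For a frozen field, Chatzigeorgiou, Morfe, Otto and Wang \cite{CMOW} removed the corrections, and Armstrong, Bou-Rabee and Kuusi \cite{ABK} proved a central limit theorem with the exact constant. A result of the latter kind for the stochastic Burgers equation is in \cite{CMT}.

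We prove both predictions for \eqref{eq:fluid}--\eqref{eq:newton}. The starting point is the approach of Keller-Ressel and M\"uller \cite{KM} to stochastic Stefan problems. They shift the solution along the moving boundary, which has finite variation. The motion of the boundary then becomes a single drift term, the product of a boundary value and a first derivative. This term can be handled because it only has to take values in a space where the boundary condition is lost. The frame of the body is also classical in deterministic fluid--solid interaction \cite{Serre}. Compared with the works above, our setting and method differ in three respects.
\begin{itemize}[label=$\triangleright$]
\item The particle has a size and a mass, acts back on the fluid, and has no molecular diffusivity of its own. The noise is white and acts up to its surface, and there is no ultraviolet cutoff.
\item The velocity field is a distribution, so the fixed-point argument of \cite{KM} is not available. We study the generator on the Wiener chaos instead, in the spirit of \cite{SVY,HTV,GP}.
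\item In two dimensions we obtain bounds without $\log\log t$ corrections, valid at each large time. They come from an explicit approximate corrector, a Fock space relative of the scale-by-scale construction in \cite{CMOW}. We show that it survives the insertion of a rigid disc into the fluid.
\end{itemize}

\section{A stochastic moving boundary problem for a rigid ball}

\subsection{Problem formulation}
Let $B\subset\R^d$ be the open unit ball. Extending the velocity of the fluid by that of the ball leads to the spaces
\[
H=\{\phi\in L^2(\R^d;\R^d):\ \dv\phi=0,\ \phi\text{ is constant on }B\},\qquad V=H\cap H^1(\R^d;\R^d).
\]
We write $\ell(\phi)$ for the value of $\phi$ on $B$ and equip $H$ with the scalar product of the kinetic energy,
\[
(\phi,\psi)=\int_{\R^d\setminus B}\phi\cdot\psi+m\,\ell(\phi)\cdot\ell(\psi).
\]
Dilating and mollifying shows that $V$ is dense in $H$. Let $A$ be the self-adjoint operator associated with the closed form $\int\nabla\phi:\nabla\psi$ on $V$. It is nonnegative and injective. Define $e_j\in H$ by $(e_j,\phi)=\ell_j(\phi)$.

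Elements of $V$ satisfy the no-slip condition, whereas elements of $H$ may slip. For $\phi\in V$ the derivative $\partial_j\phi$ is divergence free and vanishes on $B$. Hence, for $\phi,\psi\in V$,
\begin{equation}\label{eq:structure}
\partial_j\phi\in H,\quad (e_i,\partial_j\phi)=0,\quad (\partial_j\phi,\psi)=-(\phi,\partial_j\psi),\quad \sum_j\|\partial_j\phi\|^2=\|A^{1/2}\phi\|^2 .
\end{equation}

As in \cite{KM}, we set $u(t,x)=v(t,x+q(t))$. Formally, $\partial_tu=\dv\Sigma+\eps\,\ell\cdot\nabla u$ outside $B$, and the shifted noise is again white. We test this equation with $\phi\in D(A)$, add Newton's law, and use $\int|\nabla\phi+\nabla\phi^\top|^2=2\int|\nabla\phi|^2$. The result is
\begin{equation}\label{eq:centred}
u_t(\phi)=u_0(\phi)-\int_0^t\Big(u_s(A\phi)+\eps\sum_j u_s(e_j)\,u_s(\partial_j\phi)\Big)ds+M_t(\phi).
\end{equation}
Here $u_t(\phi)$ stands for $(u(t),\phi)$, and $M(\phi)$ is a martingale with quadratic variation $2t\|A^{1/2}\phi\|^2$.

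The Gibbs measure of the system is the white noise on $H$, that is, the centred Gaussian family $(u(\phi))_{\phi\in H}$ with covariance $(\phi,\psi)$. Fix an orthonormal basis $(\phi_i)$ of $H$ whose span is a core for $A$. We realise the white noise on $\R^{\mathbb N}$ with the standard Gaussian product measure $\PP$, the coordinates being $u(\phi_i)$. We also write $\ell_j$ for the random variable $u(e_j)$. By \eqref{eq:structure}, the integrand in \eqref{eq:centred} is an element of $L^2(\PP)$.

\begin{defn}\label{def:sol}
An \emph{equilibrium solution} of \eqref{eq:fluid}--\eqref{eq:newton} is a continuous adapted $\R^{\mathbb N}$-valued process $(u_t)_{t\ge0}$, on some filtered probability space, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $t$ the law of $u_t$ is $\PP$.
\item For every $\phi\in D(A)$, equation \eqref{eq:centred} holds with a continuous martingale $M(\phi)$ of quadratic variation $2t\|A^{1/2}\phi\|^2$.
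\end{enumerate}
The position of the ball is $q(t)=\eps\int_0^t\ell(u_s)\,ds$.
\end{defn}

\subsection{Assumptions and main results}
We assume throughout that $d\in\{2,3\}$, $m>0$ and $\eps>0$. No smallness is required.

\begin{thm}[Equilibrium dynamics]\label{thm:wp}
An equilibrium solution exists and is unique in law. It is a stationary ergodic Markov process.
\end{thm}

The next result shows that in three dimensions the Stokes--Einstein formula is never exact, but is correct to leading order.

\begin{thm}[Stokes--Einstein law]\label{thm:3d}
Let $d=3$. There is a constant $D$ with $0<D<D_0$ such that $(T^{-1/2}q(Tt))_{t\ge0}$ converges in law, as $T\to\infty$, to $\sqrt{2D}$ times a standard Brownian motion. Moreover, there is $\gamma\in(0,1]$, depending only on $m$, such that
\[
\frac{\gamma}{\Sc}\Big(1-\frac3{\Sc}\Big)\le 1-\frac D{D_0}\le\frac{\gamma}{\Sc}.
\]
\end{thm}

Our main result concerns the disc.

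\begin{thm}[Alder--Wainwright law]\label{thm:2d}
Let $d=2$.
\begin{enumerate}[label=(\alph*)]
\item There are $c,C,t_0>0$, depending on $m$ and $\eps$, such that
\[
c\,t\sqrt{\log t}\le\E|q(t)|^2\le C\,t\sqrt{\log t}\qquad\text{for all }t\ge t_0 .
\]
\item For every $\eps_0>0$ there is $C=C(m,\eps_0)$ such that, for all $\eps\le\eps_0$ and all $t>1$,
\[
\Big|\,1+\frac{\E|q(t)|^2}{4t}-\Big(1+\frac{\eps^2}{4\pi}\log t\Big)^{1/2}\Big|\le C\eps\Big(1+\frac{\eps^2}{4\pi}\log t\Big)^{1/2}.
\]
\end{enumerate}
\end{thm}

Thus \eqref{eq:heuristic} holds with relative error $O(\eps)$, uniformly in time. In physical units, the upper and lower limits of $\E|q(t)|^2/(t\sqrt{\log t})$ are both $2(k_BT/\pi\varrho)^{1/2}(1+O(\eps))$. The leading term depends neither on the viscosity nor on the size or mass of the disc.

\begin{rmk}
The model has no convective term $v\cdot\nabla v$, the ball does not rotate, and the system is in equilibrium. We do not remove these restrictions. Nor do we prove that $\E|q(t)|^2/(t\sqrt{\log t})$ converges for fixed $\eps$.
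\end{rmk}

\subsection{Overview of the proof}
Since $\ell$ is a function of $u$, the position of the ball is an additive functional of the centred process. We analyse it in three steps.
\begin{itemize}[label=$\triangleright$]
\item In Section~\ref{sec:gen} we show that polynomials form a core for the generator $\cL$ of \eqref{eq:centred}, and we deduce Theorem~\ref{thm:wp}.
\item In Section~\ref{sec:3d} we solve the corrector equation $-\cL\chi=\eps\ell_1$ for $d=3$. This is possible because the ball has a finite mobility.
\item For $d=2$ the mobility is infinite. In Section~\ref{sec:2d} we solve $(\lambda-\cL)\chi=\eps\ell_1$ approximately, first for a fluid without the disc and then for the actual system.
\end{itemize}
The transfer in the last step uses plane waves that are modified so as to be constant on the disc. They are constructed in Appendix~\ref{app}.

\section{Solving the centred equation}\label{sec:gen}

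\subsection{Preliminaries}
We identify $L^2(\PP)$ with the symmetric Fock space over $H$; see \cite{Janson}. The component of $f$ in the $n$-th chaos is $f_n$, and $\cN$ is the number operator. Multiplication by $u(\phi)$ is the sum $a^*(\phi)+a(\phi)$ of a creation and an annihilation operator. For a one-particle operator $T$, the operator $\Gamma(T)$ acts on the $n$-th chaos as $T^{\otimes n}$, and $d\Gamma(T)$ as the sum of the copies of $T$ in the $n$ factors.

Let $\cC$ be the space of polynomials in the variables $u(\phi)$ with $\phi\in D(A)$. On $\cC$ we define
\[
S=d\Gamma(A),\qquad \nabla_j=d\Gamma(\partial_j),\qquad \cG=\sum_j\ell_j\nabla_j,\qquad \cL=-S-\eps\cG .
\]
The part of $\cC$ in each chaos is a core for $S$ on that chaos. Since $\partial_j$ is skew, $\nabla_j$ is the derivation that sends $u(\phi)$ to $u(\partial_j\phi)$. By It\^o's formula, for every equilibrium solution and every $f\in\cC$,
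\begin{equation}\label{eq:mart}
M^f_t=f(u_t)-f(u_0)-\int_0^t\cL f(u_s)\,ds\ \text{ is a martingale},\quad \E (M^f_t)^2=2t\|S^{1/2}f\|^2 .
\end{equation}

For $\lambda>0$ we put $\|f\|_{1,\lambda}^2=\lambda\|f\|^2+\|S^{1/2}f\|^2$ and denote the dual norm by $\|\cdot\|_{-1,\lambda}$. For a functional $\alpha$ on $V$ we put $\|\alpha\|_*=\sup_\psi|\alpha(\psi)|/\|A^{1/2}\psi\|$, and we identify $\phi\in H$ with the functional $\psi\mapsto(\psi,\phi)$. By symmetry,
\begin{equation}\label{eq:sym}
\|S^{1/2}g_n\|^2=n\,\|(A^{1/2}\otimes1\otimes\dots\otimes1)g_n\|^2 .
\end{equation}
This gives $\|a(\alpha)g\|\le\|\alpha\|_*\|S^{1/2}g\|$ and, by duality,
\begin{equation}\label{eq:create}
\|a^*(\alpha)f\|_{-1,\lambda}\le\|\alpha\|_*\|f\| .
\end{equation}

\begin{lem}\label{lem:G}
For $f,g\in\cC$,
\begin{equation}\label{eq:Gform}
\la g,\cG f\ra=\sum_j\big(\la a(e_j)g,\nabla_jf\ra-\la\nabla_jg,a(e_j)f\ra\big).
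\end{equation}
In particular, $\cG$ is skew and changes the chaos index by one. Moreover,
\begin{equation}\label{eq:Gbound}
\sum_j\|\nabla_jf_n\|^2\le n\|S^{1/2}f_n\|^2,\qquad \|\cG f_n\|\le C(n+1)\|S^{1/2}f_n\| .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:structure}, $\nabla_j$ is skew and commutes with $a(e_j)$. Writing $\ell_j=a^*(e_j)+a(e_j)$ gives \eqref{eq:Gform}. The triangle inequality over the $n$ factors and the last identity in \eqref{eq:structure} give
\[
\Big(\sum_j\|\nabla_jf_n\|^2\Big)^{1/2}\le n\|(A^{1/2}\otimes1\otimes\dots\otimes1)f_n\|.
\]
By \eqref{eq:sym} this is the first bound. The second follows because multiplication by $\ell_j$ has norm at most $2\sqrt{n+1}\,\|e_j\|$ on the $n$-th chaos.
\end{proof}

\subsection{The generator}

\begin{lem}\label{lem:core}
The closure of $(\cL,\cC)$, again denoted by $\cL$, generates a strongly continuous contraction semigroup on $L^2(\PP)$. For $f\in D(\cL)$ and $g\in\cC$,
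\begin{equation}\label{eq:energy}
\la f,(\lambda-\cL)f\ra=\|f\|_{1,\lambda}^2,\qquad \la g,\cL f\ra=\la(-S+\eps\cG)g,f\ra .
\end{equation}
\end{lem}

\begin{proof}
Both identities hold on $\cC$ by Lemma~\ref{lem:G}. They pass to the closure, since the first shows that convergence in the graph norm implies convergence in $\|\cdot\|_{1,\lambda}$. By the Lumer--Phillips theorem, it remains to show that $(\lambda-\cL)\cC$ is dense for some $\lambda>0$.

Let $h$ be orthogonal to this space. For $f\in\cC$ in the $n$-th chaos, \eqref{eq:Gbound} gives $|\la h_n,(\lambda+S)f\ra|\le C_n\|h\|\|f\|_{1,\lambda}$. Hence $x_n=\|h_n\|_{1,\lambda}$ is finite, and by approximation we may test with $f=h_0+\dots+h_n$. Since $\cG$ is skew,
\[
\sum_{k\le n}x_k^2=-\eps\la h_{n+1},\cG h_n\ra\le K(n+1)\,x_n\|h_{n+1}\|,
\]
with $K$ independent of $n$ and $\lambda$. In particular $x_n\le K(n+1)\|h_{n+1}\|$, so $X=\sum_nx_n^2/(n+1)^2$ is finite. Now multiply the display by $(n+1)^{-3}$, sum over $n$, and use $\|h_{n+1}\|\le\lambda^{-1/2}x_{n+1}$. This yields $X/2\le2K\lambda^{-1/2}X$, so $h=0$ if $\lambda>16K^2$.
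\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
Let $P_n$ be the projection onto the span of $\phi_1,\dots,\phi_n$. For a function $f$ of the first $n$ coordinates, let $\cL_nf$ be the conditional expectation of $\cL f$ given these coordinates. Then $\cL_n$ generates a diffusion in $\R^n$ with constant covariance, in which $u(\phi_i)$ has drift
\[
-u(P_nA\phi_i)-\eps\sum_j\big(u(P_ne_j)\,u(P_n\partial_j\phi_i)-(P_ne_j,\partial_j\phi_i)\big).
\]
The quadratic part of this vector field is orthogonal to $u$, by \eqref{eq:structure}, so the diffusion does not explode. The integration by parts behind \eqref{eq:Gform} gives $\int\cL_nf\,d\PP=0$ for $f\in C_c^\infty(\R^n)$. The standard Gaussian measure is therefore invariant, by Echeverr\'ia's theorem \cite[Theorem~4.9.17]{EK}.

Start the diffusion in this measure, and add independent standard Gaussian coordinates $i>n$ that are constant in time. The resulting processes have law $\PP$ at every time. The drift of each coordinate is bounded in $L^4(\PP)$ uniformly in $n$, so the processes are tight by Kolmogorov's criterion. The drifts converge in $L^2(\PP)$ to the drift in \eqref{eq:centred}, which can in turn be approximated in $L^2(\PP)$ by bounded continuous functions. Since all one-time marginals equal $\PP$, every limit point satisfies (ii) of Definition~\ref{def:sol} on the span of the $\phi_i$. This span is a core for $A$, so (ii) holds on $D(A)$.

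Now let $u$ be any equilibrium solution, with filtration $(\mathcal F_t)$. Since $u_t$ has law $\PP$, property \eqref{eq:mart} extends to all $f\in D(\cL)$. For bounded continuous $h$, the choice $f=(\lambda-\cL)^{-1}h$ gives
\[
\E\Big[\int_0^\infty e^{-\lambda s}h(u_{t+s})\,ds\,\Big|\,\mathcal F_t\Big]=\big((\lambda-\cL)^{-1}h\big)(u_t).
\]
By uniqueness of Laplace transforms, $u$ is a Markov process with semigroup $e^{t\cL}$. This determines its law. An invariant function satisfies $S^{1/2}f=0$ by \eqref{eq:energy}, and is constant because $A$ is injective.
\end{proof}

By uniqueness, the law of $q$ is invariant under rotations. We shall also need the following standard estimate; compare \cite[Chapter~2]{KLO}.

\begin{lem}\label{lem:ito}
For $h\in L^2(\PP)$ and $T>0$,
\[
\E\sup_{t\le T}\Big|\int_0^th(u_s)\,ds\Big|^2\le CT\|h\|_{-1,1/T}^2 .
\]
\end{lem}

\begin{proof}
By density we may assume that $h=(T^{-1}+S)f$ with $f\in\cC$, so that $\|h\|_{-1,1/T}=\|f\|_{1,1/T}$. The reversed process $(u_{T-t})$ has the adjoint generator, which equals $-S+\eps\cG$ on $\cC$. Let $\widehat M^f$ be its analogue of \eqref{eq:mart}. Then
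\[
2\int_0^tSf(u_s)\,ds=M^f_t+\widehat M^f_T-\widehat M^f_{T-t}.
\]
We apply Doob's inequality to these martingales, and the Cauchy--Schwarz inequality to $T^{-1}\int_0^tf(u_s)\,ds$.
\end{proof}

\section{The ball in three dimensions}\label{sec:3d}

Let $d=3$. Let $\cH_1$ be the completion of the centred elements of $\cC$ in the norm $\|f\|_1=\|S^{1/2}f\|$, and let $\cH_{-1}$ be its dual. Both spaces are orthogonal sums of their chaoses.

By Stokes' drag formula and the principle of minimum dissipation \cite{KK}, the infimum of $\|A^{1/2}\psi\|^2$ over $\psi\in V$ with $\ell(\psi)=b$ is $6\pi|b|^2$. Together with \eqref{eq:sym} this gives
\[
\|\ell_1\|_{-1}^2=\frac1{6\pi},\qquad \sum_j\|a(e_j)g\|^2\le\frac1{6\pi}\|g\|_1^2 .
\]
Lemma~\ref{lem:G} then yields a graded sector condition in the sense of \cite{SVY}:
\begin{equation}\label{eq:sector}
|\la g_{n+1},\cG f_n\ra|=|\la f_n,\cG g_{n+1}\ra|\le\sqrt{n/6\pi}\;\|f_n\|_1\|g_{n+1}\|_1 .
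\end{equation}
Thus $\cG$ extends to a bounded map from each chaos of $\cH_1$ into $\cH_{-1}$. The next lemma follows the idea of \cite{HTV}.

\begin{lem}\label{lem:R}
The space $\cL\cC$ is dense in $\cH_{-1}$, and the map $-\cL f\mapsto f$ extends to an injective contraction $\cR:\cH_{-1}\to\cH_1$. If $h\in\cH_{-1}$ has finitely many chaos components, then
\begin{equation}\label{eq:pyth}
\|\cR h\|_1^2=\|h\|_{-1}^2-\|\cR h'\|_1^2,\qquad\text{where } h'=\eps\cG S^{-1}h .
\end{equation}
\end{lem}

\begin{proof}
Suppose that $g\in\cH_1$ annihilates $\cL\cC$. Testing with $g_1+\dots+g_n$ and using \eqref{eq:sector}, we get
\[
\sum_{k\le n}\|g_k\|_1^2\le C\sqrt n\,\|g_n\|_1\|g_{n+1}\|_1 .
\]
Since $\sum_n\|g_n\|_1\|g_{n+1}\|_1<\infty$, the right-hand side tends to zero along a subsequence. Hence $g=0$, which proves density.

The identity $\|f\|_1^2=\la f,-\cL f\ra$ shows that $\cR$ is a contraction and that $\|\cR h\|_1^2=\la\cR h,h\ra$. It is injective because $\la g,h\ra=\la(S-\eps\cG)g,\cR h\ra$ for $g\in\cC$.

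Finally, $(S+\eps\cG)S^{-1}h=h+h'$, so $S^{-1}h=\cR h+\cR h'$. The scalar product of $\cR h$ and $S^{-1}h$ in $\cH_1$ is $\la\cR h,h\ra=\|\cR h\|_1^2$. The two summands are therefore orthogonal, which is \eqref{eq:pyth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3d}]
We use the martingale approximation of Kipnis and Varadhan \cite{KV}. Given $\delta>0$, choose $f^i\in\cC$ with $\|\cL f^i+\eps\ell_i\|_{-1}\le\delta$ for $i=1,2,3$. Then $\|f^i-\eps\cR\ell_i\|_1\le\delta$ and
\[
q_i(t)=M^{f^i}_t+f^i(u_0)-f^i(u_t)+\int_0^t(\cL f^i+\eps\ell_i)(u_s)\,ds .
\]
After diffusive rescaling, the last term is $O(\delta)$ in $L^2$, uniformly on compact time intervals, by Lemma~\ref{lem:ito}. The two middle terms vanish in the limit, by stationarity and because $\E\sup_{t\le1}f^i(u_t)^2<\infty$. By the ergodic theorem and the martingale central limit theorem \cite[Theorem~7.1.4]{EK}, the martingales converge jointly to a Brownian motion with covariance $2\la f^i,Sf^j\ra$. Letting $\delta\to0$ and using isotropy, we obtain the invariance principle with $D=\|\cR(\eps\ell_1)\|_1^2$. This is positive since $\cR$ is injective.

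Put $h=\eps\ell_1$, so that $\|h\|_{-1}^2=D_0$. We have $S^{-1}\ell_1=u(w)$ in $\cH_1$, where $w$ is the steady Stokes flow around a ball pulled by a unit force. Hence
\[
h'=\eps^2\sum_ju(e_j)\,u(\partial_jw).
\]
The $e_j$ are linearly independent and orthogonal to the $\partial_iw$, and $w$ is not constant. So $h'$ is a nonzero element of the second chaos. Define $\gamma$ by $\|h'\|_{-1}^2=\gamma D_0^2$. It does not depend on $\eps$, and $0<\gamma\le1$ by \eqref{eq:sector} with $n=1$. By \eqref{eq:sector} with $n=1$ and $n=2$, we also have $\|h''\|_{-1}^2\le3D_0\|h'\|_{-1}^2$.

Two applications of \eqref{eq:pyth} give
\[
D_0-D=\|\cR h'\|_1^2=\gamma D_0^2-\|\cR h''\|_1^2 .
\]
The middle term is positive by injectivity, and $0\le\|\cR h''\|_1^2\le3\gamma D_0^3$. Dividing by $D_0$ completes the proof.
\end{proof}

\section{The disc in two dimensions}\label{sec:2d}

Let $d=2$, $\eps\le\eps_0$ and $0<\lambda<1$. Constants $c,C$ may depend on $m$ and $\eps_0$, but not on $\eps$ or $\lambda$. We complexify all spaces, with scalar products conjugate-linear in the first argument. Set
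\[
\sd(r)=\Big(1+\frac{\eps^2}{2\pi}\log\frac1r\Big)^{1/2},\qquad \sd_\lambda=\sd(\sqrt\lambda).
\]
The function $\sd$ is chosen so that
\begin{equation}\label{eq:ode}
\frac{\eps^2}{4\pi}\int_r^1\frac{ds}{s\,\sd(s)}=\sd(r)-1 .
\end{equation}

\subsection{Approximate correctors}
Let $\chi=\eps(\lambda-\cL)^{-1}\ell_1$. By \eqref{eq:energy}, the Laplace transform of the velocity autocorrelation is
\[
\widehat D(\lambda)=\eps\la\ell_1,\chi\ra=\|\chi\|_{1,\lambda}^2 .
\]
The following lemma controls $\widehat D$ even when the error of an approximate solution is not small.

\begin{lem}\label{lem:compare}
Suppose that $\|(1+\cN)\Phi\|_{1,\lambda}<\infty$, and let $\mathcal E=(\lambda+S+\eps\cG)\Phi-\eps\ell_1$. Then
\[
\|\chi-\Phi\|_{1,\lambda}\le\|\mathcal E\|_{-1,\lambda},\qquad |\widehat D(\lambda)-\eps\la\ell_1,\Phi\ra|\le\widehat D(\lambda)^{1/2}\|\mathcal E\|_{-1,\lambda}.
\]
\end{lem}

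\begin{proof}
By \eqref{eq:Gbound} and approximation, we may assume that $\Phi\in\cC$. The first bound is then \eqref{eq:energy} applied to $\Phi-\chi$.

Let $\Pi f(u)=-f(-u)$. This self-adjoint involution fixes $\ell_1$, commutes with $S$ and anticommutes with $\cG$. By \eqref{eq:energy},
\[
\la\Pi\chi,(\lambda+S+\eps\cG)\Phi\ra=\la\chi,(\lambda+S-\eps\cG)\Pi\Phi\ra=\eps\la\ell_1,\Phi\ra .
\]
Hence $\eps\la\ell_1,\Phi\ra-\widehat D(\lambda)=\la\Pi\chi,\mathcal E\ra$, and $\|\Pi\chi\|_{1,\lambda}^2=\widehat D(\lambda)$.
\end{proof}

\subsection{The fluid without the disc}
Let $\mathfrak h=L^2(\{|k|<1\},dk)$, where $dk$ is Lebesgue measure divided by $(2\pi)^2$. Put $\tau(k)=k^\perp/|k|$. We think of $h\in\mathfrak h$ as the amplitude of the plane waves $\tau(k)e^{ik\cdot x}$.

The Fock space over $\mathfrak h$ is the space of square integrable functions of a finite set $\sigma$ of wave vectors. The measure $d\sigma$ is $dk_1\cdots dk_n/n!$ on sets of size $n$. Writing $(a_kf)(\sigma)=f(\sigma\cup k)$, we have
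\[
(a^*(h)f)(\sigma)=\sum_{k\in\sigma}h(k)f(\sigma\setminus k),\qquad a(h)f=\int\overline{h(k)}\,a_kf\,dk .
\]
We shall repeatedly use the identity
\begin{equation}\label{eq:mecke}
\int\sum_{k\in\sigma}G(k,\sigma\setminus k)\,d\sigma=\iint G(k,\sigma)\,dk\,d\sigma .
\end{equation}

Let $S_0(\sigma)=\sum_{k\in\sigma}|k|^2$ and $P(\sigma)=\sum_{k\in\sigma}k$. The counterpart of $\cG$ is $\cG_0=\sum_j(a^*(\tau_j)+a(\tau_j))\,iP_j$. Since $\tau(k)\cdot k=0$,
\begin{equation}\label{eq:G0}
\cG_0f(\sigma)=\sum_{k\in\sigma}i\tau(k)\cdot P(\sigma\setminus k)\,f(\sigma\setminus k)+\int i\tau(k)\cdot P(\sigma)\,f(\sigma\cup k)\,dk .
\end{equation}

We label a nonempty set $\sigma=\{k_1,\dots,k_n\}$ so that $|k_1|<\dots<|k_n|$, and write
\[
r=r(\sigma)=|k_n|,\qquad Z=Z(\sigma)=\frac{|k_1|+\dots+|k_{n-1}|}{|k_n|}.
\]
Define
\begin{equation}\label{eq:F}
F(\sigma)=\frac{\eps\,\tau_1(k_1)}{|k_1|^2\,\sd(|k_1|)}\prod_{j=2}^n\frac{-i\eps\,\tau(k_j)\cdot k_{j-1}}{|k_j|^2\,\sd(|k_j|)}\qquad\text{if }|k_1|>\sqrt\lambda,
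\end{equation}
and $F(\sigma)=0$ otherwise, including for $\sigma=\emptyset$. By \eqref{eq:ode},
\begin{equation}\label{eq:overlap}
\eps\int\tau_1(k)F(\{k\})\,dk=\sd_\lambda-1 .
\end{equation}

Under the weight $r^2|F|^2$, the moduli of the wave vectors form a Poisson process. This is what allows estimates that do not lose powers of $n$.

\begin{lem}\label{lem:poisson}
For every $b\ge0$ there is $C_b$ such that
\begin{align}
\int e^{bZ}r^2|F|^2\,d\sigma&\le C_b\,\sd_\lambda,\label{eq:mom1}\\
\int e^{bZ}\Big(Z\,\sd(r)^2+r+\frac\lambda{r^2}\Big)r^2|F|^2\,d\sigma&\le C_b\,\eps^2\sd_\lambda .\label{eq:mom2}
\end{align}
Moreover, $\int n^be^{bZ}|F|^2d\sigma$ is finite.
\end{lem}

\begin{proof}
Integrate $r^2|F|^2d\sigma$ over the directions of $k_n,k_{n-1},\dots,k_1$, in this order. The angular mean of $(\tau(k)\cdot y)^2$ is $|y|^2/2$. What remains is the measure $\prod_j\mathfrak m(dr_j)$ on $\{\sqrt\lambda<r_1<\dots<r_n<1\}$, where $r_j=|k_j|$ and
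\[
\mathfrak m(dr)=\frac{\eps^2\,dr}{4\pi r\,\sd(r)^2}=-d\log\sd(r).
\]
The $\mathfrak m$-measure of $(\sqrt\lambda,r)$ is $\log(\sd_\lambda/\sd(r))$. Hence, for a nonnegative function $G$ of the moduli,
\begin{equation}\label{eq:poisson}
\int G\,r^2|F|^2\,d\sigma=\int_{\sqrt\lambda}^1\frac{\sd_\lambda}{\sd(r)}\,\mathbf E_r[G]\,\mathfrak m(dr).
\end{equation}
Under $\mathbf E_r$ the largest modulus is $r$, and the others form a Poisson process of intensity $\mathfrak m$ on $(\sqrt\lambda,r)$.

Since $\sd$ is decreasing, the exponential formula for Poisson processes gives
\[
\mathbf E_r[e^{bZ}]=\exp\int_{\sqrt\lambda}^r(e^{bs/r}-1)\,\mathfrak m(ds)\le1+\frac{C_b\,\eps^2}{\sd(r)^2}.
\]
As $Ze^{bZ}\le e^{(b+1)Z}-1$, we also get $\mathbf E_r[Ze^{bZ}]\le C_b\eps^2/\sd(r)^2$. Now insert these bounds in \eqref{eq:poisson} and use
\[
\int_{\sqrt\lambda}^1\frac{\mathfrak m(dr)}{\sd(r)}\le1,\qquad \int_{\sqrt\lambda}^1\Big(r+\frac\lambda{r^2}\Big)\mathfrak m(dr)\le C\eps^2 .
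\]
This proves \eqref{eq:mom1} and \eqref{eq:mom2}. The last claim holds because $r^2>\lambda$, $Z\le n$ and $\mathfrak m$ has finite mass.
\end{proof}

\begin{lem}\label{lem:free}
Let $R=(\lambda+S_0+\eps\cG_0)F-\eps\tau_1$, where $\tau_1$ is regarded as a function on sets of size one. Then $R(\emptyset)=0$, and for every $b\ge0$,
\[
\int e^{bZ}\frac{|R|^2}{\lambda+r^2}\,d\sigma\le C_b\,\eps^2\sd_\lambda .
\]
\end{lem}

\begin{proof}
The first claim is clear from \eqref{eq:G0}. Let $\sigma\neq\emptyset$ and $\sigma'=\sigma\setminus k_n$.

We first evaluate the integral in \eqref{eq:G0}. If $|k|<r$, then $k$ enters $F(\sigma\cup k)$ through $|k|$, one factor linear in $\tau(k)$ and one factor linear in $k$. So $F(\sigma\cup k)$ is even in $k$, while $\tau(k)\cdot P(\sigma)$ is odd, and this region contributes zero. By \eqref{eq:F} and \eqref{eq:ode}, the region $|k|>r$ contributes to $\eps\cG_0F(\sigma)$ the amount
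\[
\eps^2\int_{r<|k|<1}\frac{(\tau(k)\cdot P(\sigma))(\tau(k)\cdot k_n)}{|k|^2\,\sd(|k|)}\,dk\;F(\sigma)=(\sd(r)-1)\big(r^2+P(\sigma')\cdot k_n\big)F(\sigma).
\]
Together with the term $r^2F$ from $S_0F$, this produces $r^2\sd(r)F(\sigma)$. For $n\ge2$ that product equals $-i\eps\,\tau(k_n)\cdot k_{n-1}F(\sigma')$, and it cancels the leading part of the summand $k=k_n$ in \eqref{eq:G0}. For $n=1$ it cancels $-\eps\tau_1$ on $\{r>\sqrt\lambda\}$. Therefore $R=R_0+\dots+R_4$, where
\begin{align*}
R_0&=-\eps\,\tau_1(k_1)\,\mathbf 1_{\{n=1,\ r<\sqrt\lambda\}},\\
R_1&=\lambda F,\\
R_2&=\big(S_0(\sigma')+(\sd(r)-1)\,P(\sigma')\cdot k_n\big)F,\\
R_3&=i\eps\,\tau(k_n)\cdot(k_1+\dots+k_{n-2})\,F(\sigma'),\\
R_4&=\sum_{j<n}i\eps\,\tau(k_j)\cdot P(\sigma\setminus k_j)\,F(\sigma\setminus k_j).
\end{align*}

We bound the contributions of these terms in turn. That of $R_0$ is at most $C\eps^2$. Next,
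\[
\frac{|R_1|^2}{r^2}\le\frac\lambda{r^2}\,r^2|F|^2,\qquad \frac{|R_2|^2}{r^2}\le Z^2\sd(r)^2\,r^2|F|^2,
\]
so $R_1$ and $R_2$ are covered by \eqref{eq:mom2}.

For $R_3$, fix $\sigma'$ and write $r'=r(\sigma')$ and $Z'=Z(\sigma')$. Then $Z\le1+Z'$ and
\[
\int_{r'<|k_n|<1}\frac{|R_3|^2}{|k_n|^2}\,dk_n\le\frac{\eps^2}{4\pi}\log\frac1{r'}\,(r'Z')^2|F(\sigma')|^2\le Z'^2\,\sd(r')^2\,r'^2|F(\sigma')|^2 .
\]
This is again covered by \eqref{eq:mom2}.

For $R_4$, the Cauchy--Schwarz inequality gives
\[
|R_4|^2\le\eps^2Z\sum_{j<n}\frac r{|k_j|}\,|P(\sigma\setminus k_j)|^2|F(\sigma\setminus k_j)|^2 .
\]
Removing $k_j$ leaves $r$ unchanged and lowers $Z$ by at most one. Also $|P|\le r(1+Z)$ and $\int_{|k|<r}r|k|^{-1}dk\le r^2$. By \eqref{eq:mecke}, the contribution of $R_4$ is thus at most
\[
C_b\,\eps^2\int e^{bZ}(1+Z)^3r^2|F|^2\,d\sigma,
\]
which is covered by \eqref{eq:mom1}.
\end{proof}

\subsection{Inserting the disc}
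The next lemma embeds the long waves into $V$. It is proved in Appendix~\ref{app}. We write $L_k=\log(2/|k|)$.

\begin{lem}\label{lem:J}
There are a bounded linear map $J:\mathfrak h\to V$ and a constant $C_0\ge1$ with the following properties, for $h\in\mathfrak h$ and $\psi\in V$.
\begin{enumerate}[label=(\roman*)]
\item $\|Jh\|^2\le\int(1+C_0|k|)|h|^2dk$ and $\||k|J^*\psi\|\le C\|A^{1/2}\psi\|$, where $J^*:H\to\mathfrak h$ is the adjoint.
\item $J^*e_j=\tau_j$ and $\|e_j-J\tau_j\|_*\le C$.
\item $AJh=J(|k|^2h)+\int h(k)\,\alpha_k\,dk$ as functionals on $V$, where $\|\alpha_k\|_*\le C|k|$.
\item $\partial_jJh=J(ik_jh)+\int h(k)\,\rho^j_k\,dk$, where the $\rho_k^j$ are bounded in $H$, $\|\rho^j_k\|_*\le C|k|L_k$ and $\sum_j(e_j,\rho_k^j)=0$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:Phi}
The function $\Phi=\Gamma(J)F$ satisfies the hypothesis of Lemma~\ref{lem:compare}, and
\[
\eps\la\ell_1,\Phi\ra=\sd_\lambda-1,\qquad \lambda\|\Phi\|^2+\|\mathcal E\|_{-1,\lambda}^2\le C\eps^2\sd_\lambda .
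\]
\end{lem}

\begin{proof}
Let $\Lambda(\sigma)=\prod_{k\in\sigma}(1+C_0|k|)$, so that $1+\sum_{k\in\sigma}|k|\le\Lambda\le e^{C_0(1+Z)}$. By (i), the map $\tilde J=J(1+C_0|k|)^{-1/2}$ is a contraction. By (i) and \eqref{eq:sym}, we also have $\|S_0^{1/2}\Gamma(\tilde J^*)g\|\le C\|S^{1/2}g\|$. Since $\Gamma(J)=\Gamma(\tilde J)\Lambda^{1/2}$, it follows that
\begin{equation}\label{eq:transfer}
\|\Gamma(J)f\|\le\|\Lambda^{1/2}f\|,\qquad \|\Gamma(J)f\|_{-1,\lambda}\le C\|\Lambda^{1/2}(\lambda+S_0)^{-1/2}f\| .
\end{equation}
As $J$ is bounded into $V$, we similarly get $\|S^{1/2}\Gamma(J)f\|\le C\|\cN^{1/2}\Lambda^{1/2}f\|$. The last claim of Lemma~\ref{lem:poisson} now gives $\|(1+\cN)\Phi\|_{1,\lambda}<\infty$. The value of $\la\ell_1,\Phi\ra$ follows from (ii) and \eqref{eq:overlap}. The bound on $\lambda\|\Phi\|^2$ follows from \eqref{eq:transfer} and \eqref{eq:mom2}.

It remains to estimate $\mathcal E$. Put $e_j'=e_j-J\tau_j$. Applying (ii)--(iv) in each tensor factor, we obtain
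\begin{align*}
\ell_j\Gamma(J)f&=\Gamma(J)\big(a^*(\tau_j)+a(\tau_j)\big)f+a^*(e_j')\Gamma(J)f,\\
S\,\Gamma(J)f&=\Gamma(J)S_0f+\int a^*(\alpha_k)\Gamma(J)a_kf\,dk,\\
\nabla_j\Gamma(J)f&=\Gamma(J)\,iP_jf+\int a^*(\rho^j_k)\Gamma(J)a_kf\,dk .
\end{align*}
The last property in (iv) gives $\sum_j\ell_j\,a^*(\rho_k^j)=\sum_ja^*(\rho_k^j)\,\ell_j$. Consequently,
\begin{align*}
\mathcal E={}&\Gamma(J)R-\eps\,a^*(e_1')1+\eps\sum_ja^*(e_j')\Gamma(J)\,iP_jF\\
&+\int a^*(\alpha_k)\Gamma(J)a_kF\,dk+\eps\sum_j\int a^*(\rho_k^j)\,\ell_j\,\Gamma(J)a_kF\,dk .
\end{align*}

The first term has $\|\cdot\|_{-1,\lambda}$-norm at most $C\eps\sd_\lambda^{1/2}$, by \eqref{eq:transfer}, Lemma~\ref{lem:free} and $S_0\ge r^2$. By \eqref{eq:create} and (ii), the second and third terms together have norm at most $C\eps(1+\|\Lambda^{1/2}PF\|)$. This is at most $C\eps\sd_\lambda^{1/2}$ by \eqref{eq:mom1}.

For the two integrals we need a bound on $\ell_j\Gamma(J)f$. The commutation relations give $\|\ell_jg\|\le\|e_j\|\|g\|+2\|a(e_j)g\|$, and $a(e_j)\Gamma(J)=\Gamma(J)a(\tau_j)$ by (ii). Moreover, $|a(\tau_j)f|^2\le C\int|k||a_kf|^2dk$, because $|k|^{-1}$ is integrable on the unit disc. By \eqref{eq:mecke} and \eqref{eq:transfer},
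\[
\|\ell_j\Gamma(J)f\|\le C\|\Lambda f\| .
\]
Hence, by \eqref{eq:create}, (iii) and (iv), the two integrals have norm at most $C\int|k|L_k\|\Lambda a_kF\|\,dk$. By the Cauchy--Schwarz inequality and \eqref{eq:mecke}, the square of this integral is at most
\[
\int\frac{L_k^2}{|k|}\,dk\int|k|^3\|\Lambda a_kF\|^2dk\le C\int\Lambda^2(1+Z)\,r^3|F|^2\,d\sigma\le C\eps^2\sd_\lambda,
\]
where the last step is \eqref{eq:mom2}.
\end{proof}

\subsection{Completing the proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:2d}]
Lemmas~\ref{lem:compare} and~\ref{lem:Phi} give
\begin{equation}\label{eq:main}
|\widehat D(\lambda)-(\sd_\lambda-1)|\le C\eps\big(\widehat D(\lambda)\,\sd_\lambda\big)^{1/2},\qquad \lambda\|\chi\|^2\le C\eps^2\sd_\lambda .
\end{equation}
Solving the first inequality for $\widehat D(\lambda)$, we find $c_1,C_1>0$ such that
\begin{equation}\label{eq:twosided}
\widehat D(\lambda)\le C_1\sd_\lambda\ \text{ for all }\lambda\in(0,1),\qquad \widehat D(\lambda)\ge c_1\sd_\lambda\ \text{ whenever }\sd_\lambda\ge2 .
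\end{equation}
In particular, $|\widehat D(\lambda)-(\sd_\lambda-1)|\le C\eps\sd_\lambda$.

Take $\lambda=1/t$. Since \eqref{eq:mart} holds on $D(\cL)$,
\[
q_1(t)=M_t^\chi+\chi(u_0)-\chi(u_t)+\lambda\int_0^t\chi(u_s)\,ds,\qquad \E(M^\chi_t)^2=2t\big(\widehat D(\lambda)-\lambda\|\chi\|^2\big).
\]
By \eqref{eq:main}, the $L^2$-norm of $q_1(t)-M_t^\chi$ is at most $3\|\chi\|\le C\eps(t\,\sd_\lambda)^{1/2}$. Therefore
\[
|\E q_1(t)^2-2t(\sd_\lambda-1)|\le C\eps\,t\,\sd_\lambda .
\]
As $\E|q(t)|^2=2\E q_1(t)^2$ by isotropy, this proves (b) and the upper bound in (a).

For the lower bound, let $\mu$ be the spectral measure of the stationary process $\eps\ell_1(u_t)$. Then
\[
\widehat D(\lambda)=\int\frac{\lambda}{\lambda^2+\omega^2}\,\mu(d\omega),\qquad \E q_1(t)^2=\int\frac{2(1-\cos\omega t)}{\omega^2}\,\mu(d\omega)\ge\frac{t^2}2\,\mu(|\omega|\le1/t).
\]
For $\delta\in(0,1)$, splitting the first integral at $|\omega|=1/t$ gives
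\[
\widehat D(\delta/t)\le\frac t\delta\,\mu(|\omega|\le1/t)+2\delta\,\widehat D(1/t).
\]
Choose $\delta=c_1/4C_1$, and let $t$ be so large that $\sd_{1/t}\ge2$. Since $\sd_{\delta/t}\ge\sd_{1/t}$, the bounds \eqref{eq:twosided} yield $\mu(|\omega|\le1/t)\ge c\,\sd_{1/t}/t$. Hence $\E q_1(t)^2\ge c\,t\,\sd_{1/t}$, which is the lower bound in (a).
\end{proof}

\appendix
\section{Plane waves that are constant on the disc}\label{app}

We prove Lemma~\ref{lem:J}. Let $\pi_k(x)=\tau(k)e^{ik\cdot x}$ and $\pi(h)=\int h(k)\pi_k\,dk$. Then $\pi(h)$ is divergence free, its $L^2$-norm is $\|h\|$, and $|\pi(h)|\le\|h\|_{L^1}$ pointwise. With $\kappa=m-|B|$, the scalar product of $H$ is
\[
(\psi,\phi)=\int_{\R^2}\bar\psi\cdot\phi+\kappa\,\overline{\ell(\psi)}\cdot\ell(\phi).
\]
We correct $\pi_k$ twice. The first correction enforces the no-slip condition, and the second compensates for the excess mass $\kappa$.

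Write $\tau(k)-\pi_k=\nabla^\perp s_k$ with $s_k(0)=0$. For $|k|<1$ we have $\|s_k\|_{C^2(2B)}\le C|k|$. Fix $\zeta\in C_c^\infty(2B)$ with $\zeta=1$ on $B$, and set $c_k=\nabla^\perp(\zeta s_k)$.

Next, fix a smooth radial function $\beta\ge0$ with integral one and support in $\{1<|x|<2\}$, and let $\beta_k(x)=|k|^2\beta(|k|x)$. Let $y_k$ be the $L^2$-orthogonal projection of $\beta_k\tau(k)$ onto divergence-free fields. Thus $y_k=\beta_k\tau(k)-\nabla(\tau(k)\cdot\nabla N_k)$, where $N_k$ is the Newtonian potential of $\beta_k$. This potential is constant on $\{|x|<1/|k|\}$, so $y_k$ vanishes on $B$. By scaling, $\|y_k\|_{H^1}\le C|k|$.

We define
\[
z_k=c_k-\kappa y_k,\qquad Jh=\pi(h)+\int h(k)\,z_k\,dk .
\]
Each $z_k$ is divergence free, $\|z_k\|_{H^1}\le C|k|$, and $\pi_k+z_k=\tau(k)$ on $B$. Hence $J$ is bounded from $\mathfrak h$ to $V$, and $\ell(Jh)=\int h\tau\,dk$. The latter says that $J^*e_j=\tau_j$.

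For $\psi\in V$ we have
\begin{equation}\label{eq:pairing}
(\psi,Jh)=\int_{\R^2}\bar\psi\cdot\pi(h)+\int h(k)\,\eta_k(\psi)\,dk,
\end{equation}
where
\[
\eta_k(\psi)=\int_{\R^2}\bar\psi\cdot c_k+\kappa\,\tau(k)\cdot\Big(\overline{\ell(\psi)}-\int_{\R^2}\bar\psi\,\beta_k\Big).
\]
We claim that
\begin{equation}\label{eq:eta}
\|\eta_k\|_*\le CL_k .
\end{equation}
An integration by parts bounds the first term of $\eta_k(\psi)$ by $C|k|\|\nabla\psi\|_{L^2}$. For the second, let $\beta_0=\mathbf 1_B/|B|$, so that $\ell(\psi)=\int\psi\beta_0$. Normalise the Fourier transform so that $\hat\beta_0(0)=\hat\beta_k(0)=1$. Splitting at $|p|=|k|$ and $|p|=1$ gives
\[
\int_{\R^2}\frac{|\hat\beta_0(p)-\hat\beta_k(p)|^2}{|p|^2}\,dp\le CL_k .
\]
Plancherel's theorem and the Cauchy--Schwarz inequality now yield \eqref{eq:eta}.

\emph{Proof of (i).} Since $\pi(h)$ is divergence free, $\int\overline{\pi(h)}\cdot y_k=\int\overline{\pi(h)}\cdot\tau(k)\beta_k$. Hence $|\int\overline{\pi(h)}\cdot z_k|\le C\|h\|_{L^1}$. Expanding the square, we get
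\[
\|Jh\|^2\le\|h\|^2+C\|h\|_{L^1}^2\le\|h\|^2+C_0\int|k||h|^2dk .
\]
The bound on $|k|J^*\psi$ follows from \eqref{eq:pairing}, \eqref{eq:eta} and Plancherel's theorem.

\emph{Proof of (ii).} For divergence-free $\psi$, the integral $\int\bar\psi\cdot\pi(\tau_j)$ is the complex conjugate of the value at the origin of $\psi_j$ with its frequencies restricted to $\{|p|<1\}$. It differs from $\overline{\ell_j(\psi)}$ by at most $C\|\nabla\psi\|_{L^2}$, because $(\hat\beta_0(p)-\mathbf 1_{\{|p|<1\}})/|p|$ is square integrable. By \eqref{eq:pairing} and \eqref{eq:eta}, we conclude that $\|e_j-J\tau_j\|_*\le C+C\int L_k\,dk\le C$.

\emph{Proof of (iii).} We have $-\Delta\pi(h)=\pi(|k|^2h)$. By \eqref{eq:pairing}, the identity in (iii) holds with
\[
\alpha_k(\psi)=\int_{\R^2}\nabla\bar\psi:\nabla z_k-|k|^2\eta_k(\psi),
\]
and $\|\alpha_k\|_*\le C|k|+C|k|^2L_k\le C|k|$.

\emph{Proof of (iv).} The identity holds with $\rho_k^j=(\partial_j-ik_j)z_k$. This field is divergence free, bounded in $L^2$, and equal to $-ik_j\tau(k)$ on $B$. It therefore belongs to $H$, and $\sum_j(e_j,\rho_k^j)=-ik\cdot\tau(k)=0$. Finally,
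\[
(\psi,\rho_k^j)=-\int_{\R^2}\partial_j\bar\psi\cdot z_k-ik_j\,\eta_k(\psi),
\]
so $\|\rho_k^j\|_*\le C|k|L_k$ by \eqref{eq:eta}. \qed

\end{document}
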